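\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{The minimal volume of a log canonical threefold\\ with reduced boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\A{\mathbf{A}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\maketitle

Let $(X,B)$ be a complex projective log canonical pair of dimension $n$,
where $B$ is a nonzero reduced divisor and $K_X+B$ is ample. Such pairs
appear when one normalizes a non-normal stable variety. Their volumes have
a positive minimum for each $n$ \cite[Theorem 1.3]{HMX}. For surfaces the
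minimum is $1/462$: the example is due to V.~Alexeev and W.~Liu \cite{AL},
and the lower bound to J.~Liu and V.~Shokurov \cite[Theorem 1.4]{LS}.
Esser and Totaro extended that example to a weighted hypersurface of every
dimension, and they conjectured that it always attains the minimum
\cite[Theorem 2.1 and Conjecture 2.2]{ET}.

We prove their conjecture in dimension 3, with uniqueness. Every such
threefold pair satisfies
$$(K_X+B)^3\geq \frac{1}{1806^2\cdot 431},$$
and equality holds only for Esser and Totaro's hypersurface
$X_{1806}\subset\P^4(903,602,258,42,431)$ (Theorem \ref{main}).
In every higher dimension, we prove that their example is the unique
minimizer among well-formed weighted hypersurfaces whose boundary is a
coordinate section, with no assumption of quasi-smoothness
(Theorem \ref{hyper}). We do not settle the conjecture for arbitrary pairs
of dimension at least 4.

Sharp volume bounds are also known for several other classes of surfaces
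\cite{WLiu,LL,LShao} and for smooth threefolds of general type \cite{BDY}.
The closest argument to ours is Liu and Shokurov's. As they did, we bound the
volume by the volume of a boundary component $S$ times a pseudo-effective
threshold, and then run the minimal model program to reach Picard number 1.

From there we work with pluricanonical forms on $S$. Three independent forms
give a vector field on the cone over $X$, and this bounds the threshold in
terms of their degrees (section \ref{fieldsection}). To find forms of low
degree, we extract a root of the first one and apply the classification of
surfaces to the resulting cover (sections \ref{coversection} and
\ref{surfacesection}). This is the main step that is special to dimension 3.
It proves the inequality unless the cover is one of three explicit K3
surfaces, which are treated in sections \ref{specialsection} and
\ref{proofsection}. Section \ref{hypersection}, on hypersurfaces, can be
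read independently.

\section{Notation}
\label{notation}

Sylvester's sequence $2,3,7,43,1807,\ldots$ is given by $s_0=2$ and
$s_{j+1}=s_0\cdots s_j+1$. A weighted projective space is {\it well-formed}
if the weights have gcd 1 whenever one of them is omitted. A hypersurface in
it is well-formed if, in addition, the singular locus of the ambient space
contains no divisor of the hypersurface. We refer to \cite{Kollarsing} for
singularities of pairs and adjunction, and to \cite{BHPV} for surfaces.

A {\it standard pair} is a projective lc pair $(X,\Delta)$ over $\C$ such
that $H=K_X+\Delta$ is ample and each coefficient of $\Delta$ is $1-1/r$
for some $r\in\{1,2,\ldots,\infty\}$. We write $\vol(X)=H^n$, where
$n=\dim X$.

For a nonzero rational $m$-canonical form $\eta$ and a prime divisor $E$
over $X$, let $A_E(\eta)=\ord_E(\eta)+m$. Under a generically finite map,
this number is multiplied by the ramification index. It is nonnegative for
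the forms $df_1/f_1\wedge\cdots\wedge df_n/f_n$. The log canonical ring is
$R(X)=\bigoplus_m R_m$, with $R_m=H^0(X,\lfloor mH\rfloor)$. Thus
$\eta\in R_m$ when $A_E(\eta)$ is at least $m$ times the log discrepancy of
$E$ for all $E$, and it suffices to check this for divisors on $X$.
We call $\eta\in R_m$ a {\it cusp form} if $A_E(\eta)>0$ for all $E$ over
$X$. Cusp forms exist, because $H$ is ample.

Suppose that $(X,B)$ is a standard pair with $B$ reduced, and let $S$ be a
component of $B$. We also write $S$ for its normalization, which is a
standard pair when equipped with the different $\Delta_S$. We have
$\vol(S)=H^{n-1}\cdot S$, and taking residues gives a homomorphism
$R(X)\to R(S)$. Along a general point of a divisor with coefficient
$1-1/r<1$ in $\Delta_S$, the pair $(X,B)$ is transversally the quotient of
$(\A^2,\A^1)$ by $\mu_r$, acting freely outside the origin. So the local class
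group there is $\Z/r$, generated by $S$ \cite[section 3.3]{Kollarsing}.

For any standard pair, the cone $Y=\Spec R(X)$ is normal. Over a prime
divisor $E\subset X$ lies one prime divisor $Y_E$. Both its multiplicity over
$E$ and the order of its generic stabilizer in $G_m$ are equal to the
denominator $r$ of the coefficient $\Delta_E$ \cite{Demazure}. Choose a
rational $n$-form $\theta$ on $X$, and let $u$ be the corresponding rational
function of degree 1 on $Y$. Then $\Omega=u^{-2}du\wedge\theta$ has weight
$-1$, and $A_{Y_E}(\Omega)=r(1-\Delta_E)$. So $\Omega$ has simple poles over
$\lfloor\Delta\rfloor$ and no other zeros or poles. It follows that, for
homogeneous $g_0,\ldots,g_n\in R(X)$, the Jacobian
$$\{g_0,\ldots,g_n\}=(dg_0\wedge\cdots\wedge dg_n)/\Omega$$
lies in $R(X)$, has degree $1+\sum\deg g_i$, and vanishes over
$\lfloor\Delta\rfloor$.

\section{Pairs of minimal volume}

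We first recall the example in \cite[Theorem 2.1]{ET}. Let $T=s_{n+1}-1$.
Let $a_{n+1}$ be $(s_n^2-s_n+2)/4$ for $n$ even and $(s_n^2-3s_n+4)/4$ for
$n$ odd; this is an odd integer. Set $\epsilon_n=1$ for $n$ even and
$\epsilon_n=2$ for $n$ odd. The {\it Esser--Totaro pair} is the hypersurface
$$\{x_0^2+x_1^3+\cdots+x_n^{s_n}+x_1\cdots x_{n-1}x_n^{\epsilon_n}y^2=0\}
\subset\P^{n+1}(T/s_0,\ldots,T/s_n,a_{n+1}),$$
with boundary $\{y=0\}$. It is a standard pair of volume
$1/(T^{n-1}a_{n+1})$.

\begin{theorem}
\label{main}
Let $(X,B)$ be a complex projective lc pair of dimension $3$ with $B$ a
nonzero reduced divisor and $K_X+B$ ample. Then
$$(K_X+B)^3\geq\frac{1}{1806^2\cdot 431}=\frac{1}{1405765116}.$$
Equality holds if and only if $(X,B)$ is isomorphic to the Esser--Totaro
pair.
\end{theorem}

\begin{theorem}
\label{hyper}
Let $n\geq 4$. Let $X$ be a well-formed normal hypersurface of dimension $n$
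in a weighted projective space, and let $B$ be the divisor cut out by one of
the coordinates. If $(X,B)$ is lc and $K_X+B$ is ample, then
$$(K_X+B)^n\geq\frac{1}{(s_{n+1}-1)^{n-1}a_{n+1}}.$$
Equality holds if and only if $(X,B)$ is isomorphic to the Esser--Totaro
pair.
\end{theorem}

The proof of Theorem \ref{main} starts with a reduction to Picard number 1.
It uses two known gap theorems. By Koll\'ar, the log canonical threshold of a
reduced $\Q$-Cartier divisor on a klt threefold is never in the interval
$(41/42,1)$ \cite[section 5]{Kollarlog}. By Liu and Shokurov, if
$(Z,B_1+cB_2)$ is a projective lc surface pair with
$K_Z+B_1+cB_2\equiv 0$, where $B_1$ and $B_2\neq 0$ are effective Weil
divisors and $c<1$, then $c\leq 12/13$ \cite[Theorem 3.1]{LS}. For curves,
the corresponding bound is $2/3$.

\begin{proposition}
\label{mmp}
Let $(X,B)$ be as in Theorem \ref{main}, and let $S$ be a component of $B$.
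Let $a_0$ be a rational number with $42<a_0<\vol(S)/\vol(X)$. Then there is
a $\Q$-factorial standard pair $(X',B')$, birational to $X$ and with $B'$
reduced, such that $R(X)\subset R(X')$ and the birational transform of $S$ is
a component $S'$ of $B'$ with
$$S'\sim_{\Q}a(K_{X'}+B')\quad\text{for some }a>a_0.$$
If $\vol(X)=\vol(X')$, then the two pairs are isomorphic.
\end{proposition}

\begin{proof}
Pass to a $\Q$-factorial dlt modification. There $H-S/a_0$ is not
pseudo-effective, since its product with $H^2$ is negative. The minimal model
program for this divisor ends with a Mori fiber space $X'\to Z$ \cite{BCHM}.
Let $B'$ and $S'$ be the pushforwards of the reduced boundary and of $S$. Since $H'=K_{X'}+B'$
is big, it is ample over $Z$. So $S'\neq 0$, and $S'\equiv aH'$ over $Z$ for
some $a>a_0$.

The pair $(X',(1-1/a_0)B')$ is lc, and so $(X',B')$ is lc by the first gap
theorem. The second one, applied to $B'-S'/a$ on a general fiber, shows that
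$Z$ is a point. Thus $X'$ is a klt Fano variety of Picard number 1, and
$S'\sim_{\Q}aH'$.

Let $p\colon W\to X$ and $q\colon W\to X'$ be a common resolution, and put
$N=q^*H'-p^*H$. This divisor is $q$-exceptional, hence effective by the
negativity lemma. So $R(X)\subset R(X')$. If the volumes agree, then
$N\cdot(p^*H)^2=0$. In that case $N$ is $p$-exceptional and $p$-nef, and so
$N=0$. Since $H$ and $H'$ are ample, the pairs are isomorphic.
\end{proof}

\section{A bound for the degree of the boundary}
\label{fieldsection}

In this section, $(X,B)$ is a standard pair of any dimension $n\geq 2$ with
$B$ reduced, and $S$ is a component of $B$.

\begin{lemma}
\label{extend}
Every cusp form $\eta$ of degree $m\geq 2$ on $S$ is the residue of an
element of $R(X)$.
\end{lemma}

\begin{proof}
On a log resolution $W$, write the pullback of $H$ as $K_W+S_W+\Theta$. By
Kawamata--Viehweg vanishing, the sections of
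$m(K_W+S_W)+\lceil(m-1)\Theta\rceil$ surject onto those of
$mK_{S_W}+\lceil(m-1)\Theta|_{S_W}\rceil$. The former lie in $R(X)$. Let
$E\subset S_W$ be a divisor with log discrepancy $l$ over $(S,\Delta_S)$.
Since $\eta$ is a cusp form, $A_E(\eta)>(m-1)l$. That is,
$\ord_E(\eta)+(m-1)(1-l)>-1$, and so $\eta$ is one of the latter sections.
\end{proof}

The next proof uses a derivation of negative weight on the cone, a device
familiar from \cite{Wahl}.

\begin{proposition}
\label{field}
Suppose that $S\sim_{\Q}aH$. Let $g_1,\ldots,g_n\in R(X)$ be homogeneous
elements whose residues on $S$ are algebraically independent, and let
$\sigma=1+\sum\deg g_i$.
\begin{enumerate}
\item We have $a\leq 2\sigma$. More generally, let $\psi\neq 0$ be a
homogeneous rational function on $Y=\Spec R(X)$, algebraic over
$\C(g_1,\ldots,g_n)$, such that $\psi\,dg_1\wedge\cdots\wedge dg_n$ is
regular on the smooth locus of $Y$. Then $a\leq 2(\sigma+\deg\psi)$.
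\item If all the $g_i$ have even degree and the general fiber of
$(g_1,\ldots,g_n)\colon\Spec R(S)\to\A^n$ is one orbit of
$\{\pm 1\}\subset G_m$, then $a\leq\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\sigma'=\sigma+\deg\psi$, with $\psi=1$ in part (2). We can assume that
$a>\sigma'$. The derivation $\xi(f)=\psi\{g_1,\ldots,g_n,f\}$ of $R(X)$ has
degree $\sigma'$, and its values vanish on $Y_S$. Choose $j>0$ and
$y\in R_{ja}$ with divisor $jY_S$. Then $\xi(f)^j/y\in R(X)$ for all $f$.

Let $C$ be a component of a general fiber of
$(g_1,\ldots,g_n)\colon Y\to\A^n$ that meets $Y_S$. It is a smooth affine
curve, say of genus $\gamma$ with $\pi$ punctures, and it meets $Y_S$
transversally in $N\geq 1$ points. The vector field $\xi$ is tangent to $C$,
is not identically zero on $C$, and vanishes at these $N$ points.

For a puncture $p$, let $h_p>0$ be the maximum of $-\ord_p(f)/\deg f$ over
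the homogeneous $f\in R(X)$ of positive degree. Let $h=\sum_p h_p$. If $f$
attains the maximum, then $\ord_p\xi(f)=\ord_p\xi+\ord_p f-1$. Applying the
definition of $h_p$ to $\xi(f)^j/y$ gives
\begin{equation}
\label{puncture}
(a-\sigma')h_p\leq\ord_p\xi-1-\ord_p(y)/j.
\end{equation}
We have $\sum_p\ord_p\xi\leq 2-2\gamma-N$ and $\sum_p\ord_p y=-jN$. Therefore
$$0<(a-\sigma')h\leq 2-2\gamma-\pi,\qquad N\leq ah.$$
So $C\cong\A^1$ and $(a-\sigma')h\leq 1$.

We claim that $\ord_p\xi\leq 0$ at the puncture. Let $Z$ be the component of
a level set of $g_1$ that contains $C$. It is generically finite over $X$.
Let $\omega_Z$ be the restriction to $Z$ of $\theta/u$, which is the
contraction of $\Omega$ with the Euler vector field. So $\omega_Z$ is a
constant multiple of $\Omega/dg_1$. As $C$ moves in $Z$, the puncture sweeps
out a divisor $E$ over $Z$ with $A_E(\omega_Z)=1-\ord_p\xi$. The
$m$-canonical form given by a function $f\in R_m$ pulls back to
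$f\omega_Z^m$. Since $(X,B)$ is lc, it follows that
$\ord_p f+m(1-\ord_p\xi)\geq 0$. Taking $f$ with a pole at $p$ proves the
claim.

Now \eqref{puncture} shows that $N\geq 2$. Hence $a-\sigma'\leq 1/h\leq a/2$,
which proves (1). In (2), the whole fiber meets $Y_S$ in one orbit of
$\{\pm 1\}$. Since $N\geq 2$, the element $-1$ preserves $C\cong\A^1$, and so
it has a fixed point there. Its fixed locus therefore dominates $\A^n$ and
contains a divisor of $Y$. That is impossible, because $B$ is reduced.
\end{proof}

\section{The cyclic cover attached to a cusp form}
\label{coversection}

Let $(S,\Delta)$ be a standard pair of dimension 2. Let $x$ be a cusp form of
degree $b$ which is not a proper power of a rational pluricanonical form.
Then $\omega=x^{1/b}$ is a rational 2-form on a cyclic extension $K$ of
$\C(S)$, with Galois group $G=\mu_b$. For a divisorial valuation $E$ of $K$
and $g\in K$, write
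$$A_E=A_E(\omega)>0,\qquad p_E(g)=-\ord_E(g).$$
Thus $\omega$ is holomorphic on every smooth projective model of $K$. So $K$
has a unique smooth minimal model $V$, and $G$ acts on $V$.

Let $\overline{F}$ be the normalization of $S$ in $K$, and let $L$ be the
pullback of $\frac{1}{b}\dv(x)+\Delta$ to $\overline{F}$. This is an
effective ample $\Q$-divisor with $L^2=b\vol(S)$. The complement of its
support is the affine surface $F=\{x=1\}\subset\Spec R(S)$. We use the same
letter for the pullback of $L$ to a higher model, and we write $h_E$ for its
coefficient along $E$. The difference $A_E-h_E$ is a log discrepancy of
$(S,\Delta)$ times a ramification index, and so $0\leq h_E\leq A_E$.

Suppose that a curve $E\subset F$ lies over a curve with coefficient $1-1/r$.
The form $x$ has order $-b(1-1/r)$ there. So the ramification index is $r$
and $A_E=1$. In particular, $E$ is a curve on $V$ along which $\omega$ does
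not vanish. Let $L_V$ be the pushforward of $L$ to $V$, a nef and big
divisor, and let $D$ be its support. Then $D$ is connected, and
$O(F)=O(V-D)$.

A nonzero $g\in O(F)$ is an {\it eigenfunction of class} $m\in\Z/b$ if
$g\omega^m$ is $G$-invariant. In that case, $g\omega^m\in R_m$ if and only if
$\dv(g)+mL\geq 0$ on $\overline{F}$. Define $\deg g$ as the least $m\geq 2$
such that $g\omega^m$ is a cusp form.

Let $E\subset\overline{F}$ be a component of $L$. If it lies over a curve
with coefficient $1-1/r<1$, then $A_E-h_E$ is the ramification index divided
by $r$. Hence
\begin{equation}
\label{integral}
mh_E-p_E(g)\in(A_E-h_E)\Z\quad\text{for $g$ of class $m$.}
\end{equation}
Taking $g=1$ and $m=b$, we find that
\begin{equation}
\label{ratio}
A_E/h_E=1+b/k_E
\end{equation}
for a positive integer $k_E$. If the coefficient is 1, then $A_E=h_E$, and we
set $k_E=\infty$.

\begin{lemma}
\label{degree}
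Let $\mu\geq 1$ and $\nu\geq 0$. Suppose that $g\in O(F)$ satisfies
$p_E(g)\leq\mu A_E+\nu h_E$ for all $E$. Then $g$ is a sum of eigenfunctions
of degree at most $\mu(b+1)+\nu$.
\end{lemma}

\begin{proof}
The hypothesis is $G$-invariant, so we can assume that $g$ is an
eigenfunction. Let $m$ be the largest integer in its class with
$m\leq\mu(b+1)+\nu$. Then $m>\mu+\nu+(\mu-1)b$. So $m\geq 2$, and
$A_E(g\omega^m)>0$ for all $E$. For a component $E$ of $L$ on $\overline{F}$,
we have $bh_E\geq A_E-h_E$, and hence
$$mh_E-p_E(g)>(\mu-1)bh_E-\mu(A_E-h_E)\geq-(A_E-h_E).$$
By \eqref{integral}, or directly if $A_E=h_E$, the left side is nonnegative.
\end{proof}

Let $t$ be a nonconstant eigenfunction. Take a smooth model $W$ over $V$ and
$\overline{F}$ on which $t$ is a morphism and the support $D_W$ of $L$ has
simple normal crossings. Let $C$ be a component of a general fiber of $t$.
It has positive genus and meets $D_W$. We say that $t$ has
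{\it Weierstrass type} if $C$ has genus 1 and meets $D_W$ in only one point.

\begin{lemma}
\label{third}
Let $c=\deg t$. There is an eigenfunction $w$, algebraically independent of
$t$, with $\deg w\leq 2(1+b+c)$. If $t$ does not have Weierstrass type, we can
arrange that $\deg w\leq 1+b+c$. Also, any two algebraically independent
eigenfunctions $t$ and $w$ satisfy
\begin{equation}
\label{volume}
\vol(S)\geq\frac{2}{b\,\deg t\,\deg w}.
\end{equation}
\end{lemma}

\begin{proof}
For $\lambda\geq 0$ and small $\epsilon>0$, let
$M=\lceil(\lambda+\epsilon)L\rceil$ on $W$. Since $H^1(W,K_W+M)=0$, the
sections of $K_W+M+t^*(\infty)$ surject onto $H^0(C,K_C+M|_C)$. These sections
are forms $g\omega$ with poles bounded by $D_W+(\lambda+c)L$. Since $(W,D_W)$
is lc, they satisfy $p_E(g)\leq A_E+(\lambda+c)h_E$ for all $E$, and
$g\in O(F)$. If $h^0(C,K_C+M|_C)\geq 2$, then some such $g$ is nonconstant on
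$C$. Lemma \ref{degree} then gives $w$ with $\deg w\leq 1+b+c+\lambda$.

By Riemann--Roch, $\lambda=0$ works unless $t$ has Weierstrass type. In that
case, let $h=L\cdot C$ and $\lambda=1+b+c$. It suffices to show that
$\lambda h\geq 1$. For $m$ large and divisible, choose $f\omega^m\in R_m$ such
that $f|_C$ has a pole of order exactly $mh$. The Jacobian
$\{x,t\omega^c,f\omega^m\}\in R_{m+\lambda}$ corresponds to a constant multiple
of the function $(dt\wedge df)/\omega$. Since $\omega/dt$ is holomorphic on
$C$, this function has a pole of order at least $mh+1$ there. So
$(m+\lambda)h\geq mh+1$.

Finally, the polar divisors of $t$ and $w$ are bounded by $(\deg t)L$ and
$(\deg w)L$. The map $(t,w)$ has degree at least 2, as $V$ is not rational.
So $\deg t\,\deg w\,L^2\geq 2$.
\end{proof}

\begin{lemma}
\label{genus}
If $V$ is a K3 surface and $p_a(D)\geq 1$, then there is a nonconstant
eigenfunction of degree at most $\frac{3}{2}(b+1)$. If $V$ is abelian, there
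is one of degree at most $2(b+1)$.
\end{lemma}

\begin{proof}
Here $A_E$ is the log discrepancy of $E$ over $V$. Let $f\colon V'\to V$ be a
log resolution of $D$, and let $D'=\lceil\epsilon f^*L_V\rceil$ be the reduced
inverse image of $D$. Write $f_*O(K_{V'}+D')=I\cdot O(K_V+D)$, for an ideal $I$
of finite colength. This sheaf has $H^1=0$, by Kawamata--Viehweg vanishing.

If $I=O_V$, then $(V,D)$ is lc. We have $h^0(D)\geq p_a(D)+1\geq 2$ in the K3
case and $h^0(2D)\geq 4$ in the abelian case. Apply Lemma \ref{degree} with
$\mu=1$ or $2$.

Otherwise, choose an ideal $I'\supset I$ such that $I'/I$ has length 1,
supported at a point with maximal ideal $\mathfrak{m}$. By the vanishing,
$I'\cdot O(K_V+D)$ has a section $g\omega$ that is not in $I\cdot O(K_V+D)$.
Then $g$ is nonconstant, and
$A_E(g\omega)\geq-\ord_E(\mathfrak{m})\geq-A_E/2$ for all $E$. Apply
Lemma \ref{degree} with $\mu=3/2$.
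\end{proof}

\section{Forms of low degree on surfaces}
\label{surfacesection}

Call the cusp form $x$ {\it special} if $b\in\{30,36,42\}$ and $K$ is
generated by eigenfunctions $t,w,z$ of classes $6,14,21$ such that
\begin{equation}
\label{K3}
z^2=w^3+t^7+t^{7-b/6}
\end{equation}
and $\omega$ is a constant multiple of $dt\wedge dw/z$.

\begin{proposition}
\label{surface}
Let $x$ be a cusp form of least positive degree $b$ on a standard pair of
dimension $2$. Then either $x$ is special, or there are algebraically
independent eigenfunctions of degrees $c$ and $e$ with
$$bce<3\times 10^6\quad\text{and}\quad bce(2+b+c+e)<1.3\times 10^9.$$
\end{proposition}

We bound $b$ by the eigenvalue argument that Nikulin used for K3 surfaces
\cite{Nikulin}. For related work on small volumes of surfaces with a
holomorphic 2-form, see \cite{WLiu}.

\begin{proof}
By minimality, $x$ is not a proper power, and so section \ref{coversection}
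applies. By Lemma \ref{third}, it suffices to find a nonconstant eigenfunction
$t$, of degree $c$, that fits one row of the following table. In row (d), we
require that $t$ not have Weierstrass type.
$$\begin{array}{c|ccccc}
 & b\leq & c\leq & e\leq & bce\leq & 2+b+c+e\leq\\ \hline
\text{(a)} & 66 & 100 & 334 & 2204400 & 502\\
\text{(b)} & 42 & 129 & 344 & 1863792 & 517\\
\text{(c)} & 28 & 174 & 406 & 1978032 & 610\\
\text{(d)} & 66 & 172 & 239 & 2713128 & 479
\end{array}$$

Let $g\omega$ be a holomorphic form on $V$, where $g$ is an eigenfunction of
class $m$ with $1\leq m\leq b$. Then $p_E(g)<A_E$ for all $E$. So
$A_E(g\omega^m)>0$ and $mh_E-p_E(g)>-(A_E-h_E)$. By \eqref{integral},
$g\omega^m$ is a cusp form, and hence $m=b$. Thus $G$ acts on all of
$H^{2,0}(V)$ by one faithful character. Its $\varphi(b)$ Galois conjugates
occur in $H^2(V,\C)$ with equal multiplicities. By Noether's formula,
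$$\varphi(b)\,p_g\leq b_2(V)=10+12p_g-8q-K_V^2.$$
So $\varphi(b)\leq 22$, which gives $b\leq 66$. If $p_g=1$, we get $b\leq 42$
when $q=1$ and $b\leq 18$ when $q=2$.

If $h^0(\mu K_V)\geq 2$, then Lemma \ref{degree} gives a nonconstant
$t\in H^0(\mu K_V)/\omega^{\mu}$ with $c\leq\mu(b+1)$. So $p_g\geq 2$ gives row
(a). Assume from now on that $p_g=1$, so that $q\leq 2$. If $V$ is of general
type, then $h^0(2K_V)\geq 2$ and the general fibers of $t$ have genus at least
2. This gives row (d).

Suppose that $V$ has Kodaira dimension 1. The canonical bundle formula shows
that $h^0(2K_V)\geq 2$ if $q\leq 1$, and that $h^0(4K_V)\geq 2$ if $q=2$. So
$q=1$ and $q=2$ give row (a). If $q=0$, the elliptic fibration has a multiple
fiber and hence no section. Since $t$ comes from the base, it does not have
Weierstrass type, and we are in row (d).

By Lemma \ref{genus}, row (a) also covers abelian surfaces, and K3 surfaces with
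$p_a(D)\geq 1$. It remains to treat a K3 surface on which $D$ is a tree of
$(-2)$-curves with normal crossings. The class of $\omega$ is orthogonal to the
N\'eron--Severi group, and so $\varphi(b)\leq 22-\rho(V)$. Also, no K3 surface
has a purely non-symplectic automorphism of order 60
\cite[Main Theorem 3]{MO}, and so $b\neq 60$.

Since $D$ supports a big divisor, it contains an extended Dynkin diagram of
type $\widetilde{D}_j$, $\widetilde{E}_6$, $\widetilde{E}_7$ or
$\widetilde{E}_8$. This is the support of a fiber $\Phi$ of an elliptic pencil,
with largest multiplicity $\mu=2,3,4$ or $6$, respectively. Applying
Lemma \ref{degree} to a function with polar divisor $\Phi$ gives
$c\leq\mu(b+1)$. For $\widetilde{D}_j$, we have $\rho\geq 6$, hence $b\leq 48$,
and we are in row (a). For the other types, we have $\rho\geq 8$, hence
$b\leq 42$. So $\widetilde{E}_6$ gives row (b).

Suppose that $D$ contains no $\widetilde{D}_j$ or $\widetilde{E}_6$. Then $D$ is
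a three-armed tree $T_{2,i,j}$ with $3\leq i\leq j$. It contains a unique
$\widetilde{E}_7$ if $i\geq 4$, and a unique $\widetilde{E}_8$ if $i=3$. This
fiber $\Phi$ is $G$-invariant, and we take $t$ with polar divisor $\Phi$. If
$i\geq 5$, then $D$ contains two sections of the pencil, and we are in row (d).

If $i\leq 4$, then $D$ contains exactly one section, which is $G$-invariant. Let
$$z^2=w^3+f_4(t)w+f_6(t)$$
be the corresponding minimal Weierstrass equation over $\C[t]$. Then
$t,w,z\in O(F)$. A generator of $G$ acts by
$(t,w,z)\mapsto(\alpha t,\beta^2w,\beta^3z)$ for some $\alpha,\beta\in\C^*$. A
monomial $t^l$ in $f_4$ forces $\alpha^l=\beta^4$, and a monomial $t^l$ in $f_6$
forces $\alpha^l=\beta^6$. By minimality at $t=0$, there is a monomial with
$l\leq 3$ in $f_4$ or one with $l\leq 5$ in $f_6$.

For $\widetilde{E}_7$, we have $\deg_t f_4=5$. So
$(\alpha,\beta)=(\zeta^4,\zeta^5)$ with $\zeta$ of order $b$. The low monomial
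shows that $b$ divides $20-4l$ or $30-4l$. So $b\leq 30$, and we are in row (b).

For $\widetilde{E}_8$, we have $\deg_t f_4\leq 4$ and $\deg_t f_6=7$. So
$(\alpha,\beta)=(\zeta^6,\zeta^7)$ with $\zeta$ of order $b$. Then $b$ divides
$28-6l$ for each monomial of $f_4$, and $42-6l$ for each monomial of $f_6$. If
$b\leq 28$, we are in row (c). Otherwise $f_4=0$, $b\in\{30,36,42\}$, and the
monomials of $f_6$ are $t^7$ and $t^{7-b/6}$. After scaling the coordinates, $x$
is special.
\end{proof}

\section{The three special K3 surfaces}
\label{specialsection}

Let $x$ be a special cusp form. We no longer assume that its degree is minimal.
Let $F_0\subset\A^3$ be the surface \eqref{K3}. Its ring of $\mu_6$-invariants is
$\C[t,w^3]=\C[t,z^2]$. On $V$, let $\Phi$ be the fiber $t=\infty$, and let
$D_0\subset D$ be the union of $\Phi$ and the zero section, a tree of type
$T_{2,3,7}$. For a divisorial valuation $E$, define
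$$P_E=\max\{7p_E(t),\,3p_E(w),\,2p_E(z)\}.$$

\begin{lemma}
\label{valuation}
Suppose that $P_E>0$. Then this maximum is attained at least twice, and
\begin{equation}
\label{sum}
p_E(t)+p_E(w)+p_E(z)\geq P_E-A_E.
\end{equation}
In particular, $P_E\leq 42A_E$ and $p_E(w)\leq 2A_E+2p_E(t)$. If $P_E\geq 6A_E$,
then $p_E(f)\geq 0$ for every nonzero $f\in\C[t,w^3]$.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{K3}. Since
$A_E(df/f\wedge dg/g)\geq 0$, we have
\begin{equation}
\label{bracket}
p_E\big((df\wedge dg)/\omega\big)\leq p_E(f)+p_E(g)+A_E.
\end{equation}
Up to constants, $(dt\wedge dw)/\omega=z$ and $(dt\wedge dz)/\omega=w^2$. So both
$2p_E(z)$ and $3p_E(w)$ are at most $A_E+p_E(twz)$. This proves \eqref{sum}, and
the next two inequalities follow from it.

Let $P_E\geq 6A_E$. Suppose first that $p_E(z)=P_E/2$, and view $f$ as a
polynomial in $t$ and $w$. By \eqref{bracket} with $g=t$ or $w$, taking a partial
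derivative changes $p_E$ by at most $A_E+P_E/3-P_E/2\leq 0$. Some iterated
derivative of $f$ is a nonzero constant, and so $p_E(f)\geq 0$. Otherwise
$p_E(w)=P_E/3$. Then the same argument works with the variables $t$ and $z$,
since $A_E+P_E/2-2P_E/3\leq 0$.
\end{proof}

By Lemma \ref{degree} and \eqref{volume}, it follows that
\begin{equation}
\label{specialdegrees}
\deg t\leq 6(b+1),\quad\deg w\leq 14(b+1),\quad\deg z\leq 21(b+1),\quad
\vol(S)\geq\frac{1}{42b(b+1)^2}.
\end{equation}

\begin{lemma}
\label{affine}
Let $b$ be $36$ or $42$. If $O(F)\neq O(F_0)$, then there are algebraically
independent eigenfunctions of degrees $c$ and $e$ with $1+b+c+e\leq 5(b+1)$.
\end{lemma}

\begin{proof}
Here $F_0$ is smooth and equal to $V-D_0$. So $D$ has a component
$\Gamma\not\subset D_0$.

Suppose that $\Gamma$ is a fiber $\{t=t_0\}$. It is smooth or cuspidal, and so
$(V,\frac{5}{6}(D_0+\Gamma))$ is lc. The poles of $1/(t-t_0)$ are bounded by
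$\Gamma$. By Lemma \ref{valuation}, those of $w/(t-t_0)^2$ are bounded by
$2(D_0+\Gamma)$. Lemma \ref{degree} gives $c\leq\frac{6}{5}(b+1)$ and
$e\leq\frac{12}{5}(b+1)$, which suffices.

Suppose that $\Gamma$ is not a fiber. Since $\varphi(b)=12$, we have
$\rho(V)\leq 10$. So the ten components of $D_0$ form a basis for the rational
N\'eron--Severi group. Deleting a vertex from $T_{2,3,7}$ leaves a negative
definite diagram, except in the one case that leaves $\widetilde{E}_8$. Hence all
products of two elements of the dual basis are positive, apart from $\Phi^2=0$.
As $\Gamma$ is a nonnegative combination of the dual basis and not a multiple of
$\Phi$, we have $\Gamma^2>0$.

So $p_a(D)\geq 1$, and Lemma \ref{genus} gives a nonconstant eigenfunction of
degree $c\leq\frac{3}{2}(b+1)$. If the components $C$ of its general fibers have
genus 1, then they miss the exceptional curves of $W\to V$, since $K_W\cdot C=0$.
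So they form a pencil without base points on $V$. Both $\Gamma$ and $D_0$ support
big divisors, and so $C$ meets $D$ in at least two points. Thus this function
does not have Weierstrass type. Lemma \ref{third} gives $e\leq 1+b+c$, which
suffices.
\end{proof}

\section{Proof of the conjecture in dimension 3}
\label{proofsection}

\begin{proposition}
\label{rankone}
Let $(X,B)$ be a $\Q$-factorial standard pair of dimension $3$ with $B$ reduced.
Let $S\sim_{\Q}aH$ be a component of $B$ which has a special cusp form $x$ of
degree $b$. Then $a\leq 651$ if $b=30$, and $a\leq 572$ if $b=36$. If $b=42$ and
$a>430$, then $a=431$ and $(X,B)$ is the Esser--Totaro pair.
\end{proposition}

\begin{proof}
By Lemma \ref{extend}, the forms $z\omega^{\deg z}$, $w\omega^{\deg w}$,
$t\omega^{\deg t}$, $x$ are the residues of homogeneous elements
$x_0,x_1,x_2,x_3$ of $R(X)$. The last three have even degree. The map $(t,w)$ has
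degree 2 on $F$, and $-1\in G_m$ changes the sign of $z$. So
Proposition \ref{field}(2) and \eqref{specialdegrees} give $a\leq 21(b+1)$. That
settles the case $b=30$.

We can now assume that $b\in\{36,42\}$ and $a>10(b+1)$. By Lemma \ref{affine},
Lemma \ref{extend} and Proposition \ref{field}(1), we have $F=F_0$.

\medskip
{\it Step 1. The Jacobian $J=\{x_0,x_1,x_2,x_3\}$ is not zero.}
Otherwise the domain $\C[x_0,\ldots,x_3]\subset R(X)$ has dimension 3, and so it
maps injectively to $R(S)$. Adjoin $v=x_3^{1/b}$ to the function field of $Y$.
The functions $x_i/v^{\deg x_i}$ for $i=0,1,2$ satisfy \eqref{K3}. With $v$, they
define a map from the normalized cover of $Y$ to $\A^1\times V$, regular in
codimension 1. The pullback of the holomorphic form $v^{b-2}dv\wedge\omega$ is a
constant multiple of
$$x_3^i\,x_0^{-1}\,dx_1\wedge dx_2\wedge dx_3$$
for some integer $i$. So this form, which has weight $b-1$, is regular on the
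smooth locus of $Y$. Proposition \ref{field}(1) gives $a\leq 2b$, a
contradiction.

\medskip
{\it Step 2. The divisor of $J$.}
Let $m=1+b+\deg t+\deg w+\deg z$ be the degree of $J$. Then $m\equiv 42\pmod b$
and $m\leq 42(b+1)$. Write the divisor of $J$ on $X$ as $kS+Z$, where $k\geq 1$
and $Z$ is an effective Weil divisor not containing $S$. Since
$Z\sim_{\Q}(m-ka)H$, we have $ka\leq m$.

Attach the numbers $r=2,3,7$ to $z,w,t$. The curves $\{z=0\}$ and $\{w=0\}$ in
$F$ have generic stabilizer of order $r$ in $G$, and so does $\{t=0\}$ if $b=42$.
Their images therefore have coefficient $1-1/r$ in $\Delta_S$. Along each image,
the local class group of $X$ is $\Z/r$, generated by $S$. Since $H$ is a Weil
divisor and $r$ divides $m$, the divisor $mH$ is Cartier there. If $r$ does not
divide $k$, then $Z$ is not Cartier there. In that case $Z|_S$ has coefficient at
least $1/r$ along the curve.

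Let $\kappa$ be the product of those of $z$, $w$, and (if $b=42$) $t$ for which
$r$ does not divide $k$. We have shown that the pullback $Z_F$ of $Z$ to
$\overline{F}$ is at least $\dv(\kappa)$ on $F$. For $N$ sufficiently divisible,
it follows that
$$NZ_F=N(m-ka)L+\dv(\kappa^Nf)$$
for some nonzero $f\in O(F)^G\subset\C[t,w^3]$. By Lemma \ref{valuation}, every
component $E$ of $L$ with $P_E\geq 6A_E$ satisfies
\begin{equation}
\label{key}
ka\leq m-p_E(\kappa)/h_E.
\end{equation}

\medskip
{\it Step 3. The components of $L$.}
Let $d$ be the maximum of $P_E/h_E$ over the components of $L$ on $\overline{F}$,
and fix $E$ attaining it. By \eqref{ratio}, $d\leq 42(b+1)$. Let $g$ be $z$, $w$
or $t$, which has class $42/r$. By Lemma \ref{valuation}, $g\omega^j$ is a cusp
form whenever $j>42/r$ is in this class and $\dv(g)+jL\geq 0$. Hence
$$m\leq 1+4b+\tfrac{41}{42}\max\{d,42\}.$$
Since $m\geq a>10(b+1)$, we get $d>6(b+1)$. So \eqref{key} applies to $E$.

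Let $\gamma$ be the sum of $1/r$ over those of $z,w,t$ that do not occur in
$\kappa$. By \eqref{sum}, $p_E(\kappa)/h_E\geq(1-\gamma)d-(b+1)$. Therefore
\begin{equation}
\label{estimate}
ka\leq 2+5b+(\gamma-\tfrac{1}{42})d.
\end{equation}
For $b=36$, this gives $a\leq 367$ if $k=1$ and $a\leq 572$ if $k=2$. If
$k\geq 3$, then $a\leq m/3\leq 518$. That settles the case $b=36$.

Let $b=42$, so that $a>430$. Then $k\leq 4$. For $k=1$, \eqref{estimate} gives
$a\leq 212$. For $k=3$ or $4$, it gives $ka\leq 1072$. So $k=2$ and $\kappa=tw$,
and \eqref{estimate} shows that $d>1360$.

A component $E'$ of $L$ with $k_{E'}\geq 2$ has $P_{E'}/h_{E'}\leq 42\cdot 22=924$.
So $k_E=1$. For a component with $k_{E'}=1$, \eqref{integral} says that
$p_{E'}(g)/h_{E'}$ is an integer congruent to $42/r$ modulo 42. Since the maximum
defining $P_E$ is attained twice, $d$ is congruent to 42 modulo 252, 588 or 882.
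So $d$ is 1554 or 1806.

Suppose that $d=1554$. By the previous paragraph, $p_{E'}(t)/h_{E'}\leq 216$ for
every component $E'$. So $m\leq 43+216+518+777=1554$. Also
$p_E(tw)/h_E\geq 777-43$. Then \eqref{key} gives $2a\leq 820$, a contradiction.
Hence $d=1806$.

\medskip
{\it Step 4. The surface $S$.}
Now $P_E=42A_E$, and so $p_E(t)=6A_E$ by \eqref{sum}. The only divisorial
valuation with this property is the component of multiplicity 6 in $\Phi$. On the
other hand, giving $t,w,z$ the weights $6,14,21$ defines a filtration of $O(F)$
whose graded ring $\C[t,w,z]/(z^2-w^3-t^7)$ is a domain. The resulting divisorial
valuation is monomial on $\C(t,w)$, and so it has $A=21-6-14=1$ and $p(t)=6$. Thus
$p_E$ is this weighted degree, and $h_E=1/43$.

Let $g\omega^j\in R_j$, and write $g$ as a polynomial of degree at most 1 in $z$.
Each of its monomials has a weight $i$ with $43i\leq j$ and $43i\equiv j\pmod{42}$.
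It follows that $x_0,\ldots,x_3$ have degrees $903,602,258,42$, that $m=1806$, and
that
$$R(S)=\C[x_0,x_1,x_2,x_3]/(x_0^2-x_1^3-x_2^7-x_3^{43}).$$
So $S=\P^2$ and $\Delta_S=\sum_{i=0}^3(1-1/s_i)\Lambda_i$, where the lines
$\Lambda_i=\{x_i=0\}$ are in general position. The divisor $H|_S$ has degree
$1/1806$. By inversion of adjunction, $(X,B)$ is plt near $S$. Since $S$ is ample,
it follows that $B=S$.

\medskip
{\it Step 5. The threefold $X$.}
Let $Q$ be a Weil divisor on $X$. The description of the local class groups shows
that $1806\deg(Q|_S)$ is an integer. It is divisible by $s_i$ exactly when $Q$ is
Cartier at the generic point of $\Lambda_i$. Taking $Q=S$, we see that $a$ is an
integer prime to 1806.

The divisor $Z|_S$ has degree $1-2a/1806<1$. So it equals
$\sum(e_i/s_i)\Lambda_i$ with $0\leq e_i<s_i$. Since $k=2$, we have $e_0=0$ and
$e_1,e_2,e_3\geq 1$. Thus
$$2a=1806-602e_1-258e_2-42e_3.$$
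As $a>430$, this leaves $a=452$ or $431$. So $a=431$.

The class $431H-S$ is torsion, and it is Cartier at the generic point of every
curve in $S$. Consider the corresponding connected cyclic cover of $X$. The inverse
image of $S$ is connected because it is ample, and normal because the pair is plt
near it. It is \'etale over $\P^2$ in codimension 1, and so the cover is trivial.
Hence there is an element $y\in R_{431}$ with divisor $S$, and $R(X)/(y)=R(S)$.

So $R(X)$ is generated by $x_0,\ldots,x_3,y$ with one relation, of degree 1806. By
Step 1, the relation involves $y$. A monomial of degree 1806 in which $y$ has
exponent $j\geq 1$ must contain $x_i$ unless $s_i$ divides $j$. The only such
monomial is $x_1x_2x_3^2y^2$. After scaling the variables, $(X,B)$ is the
Esser--Totaro pair.
\end{proof}

\begin{proof}
(Theorem \ref{main})
Let $M=1806^2\cdot 431$, and suppose that $\vol(X)\leq 1/M$. Let $S$ be a component
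of $B$, and put $\alpha=\vol(S)/\vol(X)\geq M\vol(S)$. Apply
Proposition \ref{surface} to $S$.

Suppose that $x$ is not special. By \eqref{volume}, $\alpha\geq 2M/(bce)$, which is
greater than both 42 and $2(2+b+c+e)$. So Proposition \ref{mmp} gives a pair
$(X',B')$ with $a>2(2+b+c+e)$. On $S$ we have three algebraically independent cusp
forms: $x$ (or $x^2$ if $b=1$) and the two forms of degrees $c$ and $e$. They extend
to $R(X)\subset R(X')$ by Lemma \ref{extend}. This contradicts
Proposition \ref{field}(1).

So $x$ is special. For any model $X'$ as in Proposition \ref{mmp},
Lemma \ref{extend} shows that cusp forms of degree at least 2 on $S$ are cusp forms
on $S'$. So $x$ is special on $S'$ as well. By \eqref{specialdegrees}, we have
$\alpha>1160$ if $b=30$ and $\alpha>679$ if $b=36$. Both are impossible, by
Propositions \ref{mmp} and \ref{rankone}.

Thus $b=42$. Then $\alpha\geq 431$, with strict inequality if $\vol(X)<1/M$. The same
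two propositions exclude $\alpha>431$, and so $\vol(X)=1/M$. Finally, take $a_0=430$
in Proposition \ref{mmp}. Then $(X',B')$ is the Esser--Totaro pair. It has the same
volume as $(X,B)$, and so the two pairs are isomorphic.
\end{proof}

\section{Weighted hypersurfaces in all dimensions}
\label{hypersection}

For positive numbers $q=(q_0,\ldots,q_n)$ with sum less than 1, define
$$r_j(q)=1-q_0-\cdots-q_j,\qquad\lambda_j(q)=\frac{r_j(q)}{q_0\cdots q_j}.$$
For $q_i=1/s_i$, all the $\lambda_j$ are equal to 1. We will use that
$1/s_0+\cdots+1/s_j$ is the unique largest sum of $j+1$ unit fractions that is less
than 1 \cite{Sound}. The following lemma is Soundararajan's proof of that fact, in a
slightly more general setting.

\begin{lemma}
\label{compare}
If $q_0\geq\cdots\geq q_n$ and $\lambda_j(q)\geq\lambda_j(p)$ for all $j$, then
$r_n(q)\geq r_n(p)$.
\end{lemma}

\begin{proof}
If not, then $q_0\cdots q_n<p_0\cdots p_n$. Take the largest $j$ with
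$q_j\cdots q_n\leq p_j\cdots p_n$. Then $q_j\cdots q_l\leq p_j\cdots p_l$ for all
$l\geq j$. By summation by parts,
$$\sum_{i\geq j}(p_i-q_i)\geq\sum_{i\geq j}q_i\log(p_i/q_i)\geq 0.$$
By induction on $n$, we also have $\sum_{i<j}(p_i-q_i)\geq 0$. This is a
contradiction.
\end{proof}

\begin{proof}
(Theorem \ref{hyper})
Let $X$ have degree $d$. Call the coordinates $x_0,\ldots,x_n,y$, with weights
$a_0\geq\cdots\geq a_n$ and $a$, where $B=\{y=0\}$. Let $f(x_0,\ldots,x_n)$ be the
equation of $B$. Then $K_X+B=O_X(\alpha)$ with $\alpha=d-\sum_{i\leq n}a_i\geq 1$.
Put $q_i=a_i/d$, $r=r_n(q)=\alpha/d$, and $\lambda=\lambda_n(q)$. The equation of $X$
involves $y$, since otherwise $X$ would not be lc at $[0,\ldots,0,1]$. So $a\leq d$.

By inversion of adjunction and adjunction on the affine cone, the pair
$(\A^{n+1},\{f=0\})$ is lc outside the origin. For a real vector $u$, let
$\nu=\max u_i/q_i$. The weight vector $\nu q-u$ is nonnegative and has a zero entry.
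So $f$ has a monomial $x^e$ with $(\nu q-u)\cdot e\leq\sum(\nu q_i-u_i)$. Thus
\begin{equation}
\label{newton}
\nu\geq u\cdot e\geq\nu r+\sum u_i.
\end{equation}
This has two consequences. First, the exponent vectors of $f$ span $\Q^{n+1}$: if
$u\neq 0$ and $\sum u_i\geq 0$, then the right side is positive. Second,
$\nu\geq 1+\sum u_i$ for every nonzero vector $u$ of nonnegative integers.

We deduce that $\lambda_j(q)\geq 1$ for all $j$, by Averkov's argument for lattice
simplices \cite{Averkov}. The linear forms $u_i/q_i-\sum_{l\leq j}u_l$, for
$i\leq j$, have determinant $\lambda_j(q)$. If this were less than 1, Minkowski's
theorem would give a nonzero integer vector $u$ on which they all have absolute value
less than 1. The sum $\sum u_l$ cannot be zero, and so we can assume it is positive.
Then all $u_i>0$ for $i\leq j$, and $\nu<1+\sum u_l$, a contradiction. In particular,
$q_0\leq 1/2$.

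Let $\tau=s_n-1\geq 1806$, so that $T=\tau(\tau+1)$, and put $\rho=Tr$. Compare $q$
with $(1/s_0,\ldots,1/s_{n-1},1/(\tau+\lambda))$ by Lemma \ref{compare}. This gives
\begin{equation}
\label{rho}
r_{n-1}(q)\geq\frac{1}{\tau},\qquad\rho\geq\frac{\lambda(\tau+1)}{\tau+\lambda}\geq 1.
\end{equation}

Choose $n+1$ monomials of $f$ whose exponent matrix $(e_{ki})$ is invertible. The
diagonal group fixing these monomials contains $\mu_d$, say with index $\iota$. The
matrix $\Pi=(e_{ki}q_i)$ has nonnegative entries and row sums 1. So
$\delta=|\det\Pi|=\iota d\,q_0\cdots q_n$ is at most 1. We compute that
$$\lambda=\frac{\alpha\iota}{\delta},\qquad
T^n\vol(X)=\frac{T^n\alpha^nd}{a_0\cdots a_na}=\frac{\iota}{\delta}\cdot\frac{d}{a}\cdot\rho^n.$$

Assume that $\vol(X)\leq 1/(T^{n-1}a_{n+1})$. Then $T^n\vol(X)<4.01$. By \eqref{rho},
$\lambda<2$. So $\alpha=\iota=1$, $\lambda=1/\delta$, $\rho=T/d$, and
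$\rho-1\geq 0.99(\lambda-1)$. Now $\lambda\rho^4<4.01$ gives $\lambda<4/3$.

\medskip
We next show that $\Pi$ is close to a permutation matrix. Let $1-\eta_k$ be the largest
entry in row $k$. The squared length of that row is at most
$\min\{1-\eta_k,\,(1-\eta_k)^2+\eta_k^2\}$. By Hadamard's inequality, it is at least
$\delta^2>9/16$. So $\eta_k<1/3$, and then the length is at most $1/(1+\eta_k)$.
Hadamard's inequality now gives $\sum\eta_k\leq\lambda-1<1/3$. Every column sum of
$\Pi$ is at least $\delta$, since all minors have absolute value at most 1. So each
column contains exactly one of the row maxima.

Let $I$ be the set of $i$ such that $x_i$ occurs in only one of the chosen monomials,
say with exponent $c_i$. For $i\notin I$, column $i$ has a second entry, of size at
least $q_i$. Hence
$$\epsilon:=\sum_{i\notin I}q_i\leq\lambda-1.$$
For $i\in I$, we have $c_iq_i>2/3$, and so $c_i\geq 2$. Multiplying $x_i$ by a $c_i$th
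root of unity fixes the chosen monomials. As $\iota=1$, it follows that $c_i$ divides
$d$ and all $a_l$ with $l\neq i$ and $l\leq n$. By well-formedness, the $c_i$ are
pairwise coprime and prime to $a$.

Consider a monomial in the equation of $X$ in which $y$ has exponent $k\geq 1$. It
contains $x_i$ for every $i\in I$ with $c_i\nmid k$. So
\begin{equation}
\label{lastweight}
\frac{ka}{d}\leq r+\epsilon+\sum_{i\in I,\ c_i\mid k}q_i.
\end{equation}
The last sum is empty if $k=1$, and it is at most $1/2$ if $k$ is 2 or 3. If $k\geq 4$,
then $4a\leq d$. Since $r+\epsilon<1/2$, in all cases we get
$4a\leq d+2+2\epsilon d\leq(T+2)(1+2\epsilon)$. As $\vol(X)=\lambda/(d^{n-1}a)$, our
assumption gives
\begin{equation}
\label{final}
(1+0.99\epsilon)^n\leq\lambda\rho^{n-1}\leq(1+2\epsilon)\,\frac{T+2}{4a_{n+1}}.
\end{equation}

For $n$ even, the last fraction is 1, and so $\epsilon=0$. For $n\geq 5$ odd, the
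fraction is less than $1+2/(\tau-1)$. If $\epsilon>0$, then
$\epsilon\geq q_n\geq 1/\tau-2/T$ by \eqref{rho}. So the right side of \eqref{final} is
at most $(1+2\epsilon)(1+2.01\epsilon)$, which is less than $(1+0.99\epsilon)^5$. Thus
$\epsilon=0$ in both cases.

The chosen monomials are therefore the powers $x_i^{c_i}$, and $d=c_0\cdots c_n$. Also
\eqref{final} gives $d>\tau(\tau-1)$. The number $\lambda_{n-1}(q)$ is now a positive
integer. If it were at least 2, comparison with
$$p=\big(1/s_0,\ldots,1/s_{n-2},\,1/(s_{n-1}+1),\,2/s_{n-1}^2\big)$$
would give $d\leq s_{n-1}^2(s_{n-1}^2-1)/2<\tau(\tau-1)$. So it is 1. Writing
$d'=c_0\cdots c_{n-1}$, we get $r_{n-1}(q)=1/d'$ and $d=d'(d'+1)$. Then \eqref{rho} and
$d>\tau(\tau-1)$ force $d'=\tau$. By the uniqueness statement above, $c_i=s_i$ for all
$i$, and $d=T$.

It follows that $f$ is a Fermat polynomial, that $a$ is odd, and that
$a\geq a_{n+1}>T/5$. By \eqref{lastweight}, every monomial involving $y$ has $k=2$. So
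it is $x_1\cdots x_ny^2$ times a monomial of degree $T/2+1-2a$. Since $a\geq a_{n+1}$,
this degree is 0 for $n$ even, and it is 0 or $a_n=\tau$ for $n$ odd. For $n$ odd,
degree 0 would give $a=a_{n+1}+\tau/2$, which is even. So $a=a_{n+1}$ in both cases,
and the monomial is $x_1\cdots x_{n-1}x_n^{\epsilon_n}y^2$. After scaling the variables,
$(X,B)$ is the Esser--Totaro pair.
\end{proof}

\end{document}
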